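\documentclass[12pt]{article}
\usepackage{amsthm, amsmath, amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\nc}{\newcommand}
\nc{\cH}{{\mathcal H}}
\nc{\cA}{{\mathcal A}}
\nc{\cX}{{\mathcal X}}
\nc{\cT}{{\mathcal T}}
\nc{\bC}{{\mathbb C}}
\nc{\bR}{{\mathbb R}}
\nc{\bZ}{{\mathbb Z}}
\nc{\bP}{{\mathbb P}}
\nc{\tr}{\operatorname{tr}}
\nc{\re}{\operatorname{Re}}

\begin{document}

\title{Monodromy of compact surfaces of constant\\ mean curvature one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\em We determine which representations in $PSL(2,\bC)$ of the fundamental group of a closed surface of genus at least two admit an equivariant immersion of constant mean curvature one (cmc-$1$) in hyperbolic space. They are the non-elementary representations that lift to $SL(2,\bC)$. Hence every non-elementary homotopy class of closed surfaces in an oriented hyperbolic $3$-manifold contains infinitely many cmc-$1$ immersions. By the same method we show that an irreducible representation in $SL(2,\bC)$ is the holonomy of a holomorphic connection on the trivial bundle over some compact Riemann surface if and only if it is non-elementary.}
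\vskip3mm
\noindent {\scriptsize {\bf Key words:} Bryant surfaces, non-abelian period problem, Riemann--Hilbert problem.}
\end{abstract}

\subsection*{Introduction}

Write the hyperbolic space as $\cH^3=\{aa^\ast: a\in SL(2,\bC)\}$. Bryant \cite{bryant} showed that a simply connected cmc-$1$ surface is parametrized by $f=FF^\ast$, where $F$ is a holomorphic map to $SL(2,\bC)$ and
\begin{equation}\label{null}
\Theta=dF\cdot F^{-1}\quad\text{satisfies}\quad \det\Theta=0 .
\end{equation}
Let $\Sigma$ be a surface with fundamental group $\Pi$ and universal covering $\widetilde\Sigma$. We say that $f:\widetilde\Sigma\to\cH^3$ has {\em monodromy} $\rho:\Pi\to PSL(2,\bC)$ if $f\circ\gamma=\rho(\gamma)\cdot f$ for all $\gamma\in\Pi$. In terms of $F$ this reads
\begin{equation}\label{two}
F\circ\gamma=\pm\,\rho(\gamma)\,F\,m(\gamma)^{-1},\qquad m:\Pi\to PSU(2).
\end{equation}
To achieve (\ref{two}) is a non-abelian period problem.

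Pirola \cite{pirola} studied this problem by means of flat unitary bundles. For trivial $\rho$ he realized every non-abelian $SU(2)$-monodromy $m$, after removing finitely many points from the surface. In the last section of his paper he formulated the periodic case, where $\rho$ is not trivial, and left open the search for conditions under which it can be solved.

On open Riemann surfaces there are now very general existence theorems for cmc-$1$ surfaces \cite{ach,ah}. They rest on Runge approximation. On a compact surface the holomorphic data depend on finitely many parameters, and there are just as many period conditions. Our main result solves the periodic problem in this case. Recall that $\rho$ is {\em elementary} if its image fixes a point of $\cH^3$, or a point at infinity, or preserves a geodesic.
\bigskip

\noindent{\bf Existence Theorem}\ {\em Let $\Sigma$ be a closed oriented surface of genus $g\geq2$ and let $\rho:\Pi\to PSL(2,\bC)$ be a homomorphism.
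\begin{enumerate}
\item[a)] There is a cmc-$1$ immersion $\widetilde\Sigma\to\cH^3$ with monodromy $\rho$ if and only if $\rho$ is non-elementary and lifts to $SL(2,\bC)$.
\item[b)] If $\rho$ is non-elementary and does not lift, it is the monodromy of a branched cmc-$1$ immersion with exactly one branch point on $\Sigma$, of order one.
\end{enumerate}
For every non-elementary $\rho$ there are infinitely many such maps, whose conformal structures leave every compact subset of the moduli space.}
\bigskip

The representation need not be discrete or faithful. For discrete groups we obtain:
\bigskip

\noindent{\bf Corollary}\ {\em Let $M$ be a complete oriented hyperbolic $3$-manifold. A map $\Sigma\to M$ is homotopic to a cmc-$1$ immersion if and only if the image of $\Pi$ in $\pi_1(M)$ is non-elementary. In that case it is homotopic to infinitely many pairwise non-isometric ones. If $M$ is closed, it contains infinitely many closed immersed cmc-$1$ surfaces of each genus $g\geq 2$, and also infinitely many $\pi_1$-injective ones.}
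\bigskip

Karcher \cite{karcher} constructed cmc-$1$ surfaces with compact fundamental domain for certain reflection groups. The min-max theory of Zhou and Zhu \cite{zz} gives a closed cmc-$1$ surface in every closed hyperbolic $3$-manifold, but does not prescribe its genus or its homotopy class. Tarantello and Trapani \cite{ta,tt}, following Gon\c calves and Uhlenbeck \cite{gu}, solve the Gauss--Codazzi equations on a given compact Riemann surface; there the monodromy is an outcome of the construction. The condition in a) is the one found by Gallo, Kapovich and Marden \cite{gkm} for complex projective structures. A cmc-$1$ surface requires two branched projective structures with the same ramification points. One of them must be unitary, and their difference must vanish at those points.
\medskip

Pirola also states the period problem as a question on the holonomy of a holomorphic Higgs field $\Theta$ on the trivial bundle, without the condition $\det\Theta=0$. On compact surfaces, to determine the possible holonomies is the Riemann--Hilbert problem raised by Ghys (see \cite{cdhl}). Biswas, Dumitrescu, Heller and Heller found examples whose holonomy is Fuchsian \cite{bdhh1} or lies in a cocompact lattice \cite{bdhh2}. The best result known to us is that of Lin and Markovi\'c \cite{lm}, who realize the discrete faithful representations. We settle the whole irreducible case.
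\bigskip

\noindent{\bf Holonomy Theorem}\ {\em Let $\Sigma$ be as above and let $\rho:\Pi\to SL(2,\bC)$ be irreducible. There are a complex structure $X$ on $\Sigma$ and $\Theta\in sl(2,\bC)\otimes H^0(X,\omega_X)$ such that $dF=\Theta F$ has monodromy $\rho$ if and only if $\rho$ is non-elementary. In that case infinitely many non-isomorphic $X$ occur.}
\bigskip

Both proofs take place near a nodal curve with rational components. If a node is opened to $xy=t$, a flat connection with exponent $\alpha$ is glued across the neck by $t^{\alpha}$. When $\alpha$ is not real, $t^\alpha$ takes any prescribed non-zero value for arbitrarily small $t$. So the curve can degenerate while $\rho$ stays fixed. The unitary monodromy has real exponents, and for these $|t|^{\alpha}$ tends to zero. We compensate by letting $m$ approach a reducible representation on each component, at an exponential rate. The period problem then becomes a bounded perturbation of an invertible linear system on the dual graph.

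Several ingredients come from earlier work. The pants decomposition is that of \cite{gkm}, and the description of cmc-$1$ surfaces by Schwarzian derivatives is due to Umehara and Yamada \cite{uy}. Traizet \cite{traizet} opened nodes to construct cmc-$1$ surfaces with ends. The behaviour of $t^\alpha$ is familiar from grafting and from the asymptotics of the sixth Painlev\'e equation \cite{jimbo,guzzetti}. We make no claim of embeddedness, and we do not treat reducible holonomy in the second theorem.
\medskip

Section 1 reduces the problem to projective connections and proves that the conditions in a) are necessary. Section 2 gives a normal form on a neck. In section 3 we show how to keep a representation fixed on a degenerating curve. The Existence Theorem is proved in section 4 and the Holonomy Theorem in section 5.

\section{Periodic Bryant representation}

\subsection{Null curves}

Throughout, $X$ is a compact Riemann surface of genus $g\geq2$, identified with $\Sigma$, and $\omega_X$ is its canonical bundle. We set $D(\mu)={\rm diag}(\mu,\mu^{-1})$.

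We use Bryant's theorem \cite{bryant} in the following form. If $F$ is holomorphic, non-constant and satisfies (\ref{null}), then $FF^\ast$ is a conformal branched cmc-$1$ immersion, and its branch divisor is the zero divisor of $\Theta$. Conversely, every cmc-$1$ immersion of a simply connected surface has this form for one of the two orientations, and $F$ is unique up to a constant right factor in $SU(2)$. This uniqueness gives (\ref{two}).

\begin{proposition}\label{necessary}
The monodromy $\rho$ of a cmc-$1$ immersion $f:\widetilde\Sigma\to\cH^3$ lifts to $SL(2,\bC)$ and is non-elementary.
\end{proposition}
\begin{proof}
The bundle $f^\ast T\cH^3$ descends to $\Sigma$. Its frame bundle is a reduction to $SO(3)$ of the flat bundle of $\rho$, so its class $w_2$ is the obstruction to lifting $\rho$. It is isomorphic to $T\Sigma\oplus\bR$, hence $w_2=0$.

Write $f=FF^\ast$ on $\widetilde X$. If $\rho$ fixes a point of $\cH^3$, we may assume it unitary. By (\ref{two}) the subharmonic function $\tr FF^\ast$ descends to $X$. It is then constant, and so is $F$, which is absurd.

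In the other elementary cases we may pass to a covering of degree at most two and assume that a row vector $\xi\neq0$ is an eigenvector of all the $\rho(\gamma)$. Then $\log|\xi F|^2$ changes by constants under $\Pi$. So $i\partial\bar\partial\log|\xi F|^2$ is a non-negative exact form on $X$, and it vanishes. This means that $[\xi F]\in\bP^1$ is constant. Hence $\xi\Theta$ is proportional to $\xi$, and $\xi\Theta=0$ because $\Theta$ is nilpotent. It follows that $\Theta$ is a constant matrix times a nowhere vanishing holomorphic $1$-form, which $\Pi$ multiplies by constants. Then $\deg\omega_X=0$, a contradiction.
\end{proof}

\subsection{Projective connections}

A projective connection $T$ assigns to each local coordinate a meromorphic function, with the transformation law of the Schwarzian derivative ${\bf S}$. Its {\em developing maps} are the solutions of ${\bf S}(w)=T$, that is, the ratios of independent solutions of
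\begin{equation}\label{hill}
y''+\tfrac12Ty=0 .
\end{equation}
Suppose that near a pole $z_0$
\begin{equation}\label{pole}
T=-\frac{3}{2(z-z_0)^2}+\frac{T_{-1}}{z-z_0}+T_0+\cdots .
\end{equation}
The exponents of (\ref{hill}) are $-1/2$ and $3/2$. The Frobenius recursion shows that there is no logarithmic solution exactly when
\begin{equation}\label{nolog}
\beta:=T_{-1}^2+2T_0=0 .
\end{equation}
We then call $z_0$ a {\em ramification point}. The local monodromy of (\ref{hill}) is $-I$, and the developing maps are meromorphic of local degree two. If all the poles of $T$ are ramification points, the developing maps are meromorphic on $\widetilde X$. They define a flat $PSL(2,\bC)$-bundle on $X$, whose holonomy is the {\em monodromy} of $T$.

\begin{definition}
A Bryant pair $(Q,T)$ on $X$ consists of $Q\in H^0(X,\omega_X^2)$ with simple zeros, and of a projective connection $T$ whose poles are ramification points and are zeros of $Q$. A zero of $Q$ at which $T$ is regular is called a branch point of the pair.
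\end{definition}

Since $Q$ vanishes at the poles of $T$, these are also ramification points of $T-2Q$. The following is the equivariant form of a construction in \cite{uy}.

\begin{proposition}\label{pair}
Let $(Q,T)$ be a Bryant pair. Assume that $T-2Q$ has monodromy $\rho$ and that the monodromy of $T$ is conjugate into $PSU(2)$. Then there is a conformal branched cmc-$1$ immersion $\widetilde X\to\cH^3$ with monodromy $\rho$. Its branch points are those of the pair, and they have order one.
\end{proposition}
\begin{proof}
Let $G$ be a $\rho$-equivariant developing map of $T-2Q$, and set
$$\Theta=\begin{pmatrix}G&-G^2\\1&-G\end{pmatrix}\frac{Q}{dG}.$$
Replacing $G$ by $a\cdot G$ replaces $\Theta$ by $a\Theta a^{-1}$. Hence $\Theta$ is holomorphic, it vanishes only at the branch points and there to first order, and $\gamma^\ast\Theta=\rho(\gamma)\Theta\rho(\gamma)^{-1}$. A solution $F:\widetilde X\to SL(2,\bC)$ of $dF=\Theta F$ therefore satisfies (\ref{two}) for some $m:\Pi\to PSL(2,\bC)$. The function $w=F^{-1}\cdot G$ is $m$-equivariant.

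We compute ${\bf S}(w)$ near a general point. Let $\psi=\sqrt{Q/G'}\;{}^t(G,1)$ and $\ell=(\psi_2,-\psi_1)$. Then $\Theta=\psi\ell\,dz$, $\ell\psi=0$ and $\ell'\psi=-Q$. Write $\ell''=p\ell'+q\ell$. The row $y=\ell F$ satisfies
$$y'=\ell'F,\qquad y''=py'+(q-Q)y,$$
and we have $G=-\ell_2/\ell_1$, $w=-y_2/y_1$. A ratio of solutions of $y''=py'+qy$ has Schwarzian $p'-p^2/2-2q$. Thus ${\bf S}(w)={\bf S}(G)+2Q=T$.

Multiplying $F$ on the right by a constant, we can make $w$ any developing map of $T$. We choose one with unitary monodromy. Then $m$ is unitary and $f=FF^\ast$ is the required map.
\end{proof}

\section{The annulus: the neck of a surface}

\subsection{Normal form}

On the annuli $xy=t$ we use the vector field $\delta=x\partial_x-y\partial_y$, which is the derivative with respect to $\log x$. Let $s\in\bC^k$ be a parameter.

\begin{lemma}\label{neck}
Let $A(x,y,s)$ be a holomorphic germ at $0$ with values in $sl(2,\bC)$. Assume that $A(0)$ has eigenvalues $\pm\alpha_0/2$, with $\alpha_0\notin\bZ$. There are holomorphic germs $P(x,y,s)\in SL(2,\bC)$ and $\alpha=\alpha(xy,s)$, with $\alpha(0)=\alpha_0$, such that $PD(x^{\alpha/2})$ solves $\delta Y=AY$. The eigenvalues of $A(0,0,s)$ are $\pm\alpha(0,s)/2$.
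\end{lemma}
\begin{proof}
We may assume that $A(0)=A_0={\rm diag}(\alpha_0/2,-\alpha_0/2)$. We work in the Banach algebra of matrix power series with summable coefficients. After rescaling the variables, $a=A-A_0$ has arbitrarily small norm.

The operator $L=\delta-{\rm ad}A_0$ multiplies a monomial $x^iy^js^l$ by $i-j$ in the diagonal entries, and by $i-j\mp\alpha_0$ in the other two. Its kernel consists of the diagonal matrices that depend only on $(xy,s)$. On the closed span of the remaining monomials it has a bounded inverse. By the contraction principle the equation
$$LU+V=a+aU-UV$$
has a small solution with $V\in\ker L$ and $U$ in that span. For $P=I+U$ the equation says
$$\delta P=AP-P(A_0+V).$$
It gives $\delta\log\det P=-\tr V$. The left side contains no monomial with $i=j$, and the right side contains no other. So $\tr V=0$ and $\delta\det P=0$. We divide $P$ by $\sqrt{\det P}$ and write $A_0+V={\rm diag}(\alpha/2,-\alpha/2)$. The last assertion follows by setting $x=y=0$.
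\end{proof}

\subsection{Gluing across the neck}

We call $\alpha$ the {\em exponent} of the neck. Fix a small $r>0$. On the two ends $|x|=r$ and $|y|=r$ we have the flat frames
$$Y^+=PD(x^{\alpha/2}),\qquad Y^-=PD(y^{-\alpha/2}),$$
where the logarithms are real at $x=r$ and at $y=r$. These frames are holomorphic in $(t,s)$, {\em also at} $t=0$. For $t=e^\tau$, we join the two ends in such a way that $\log x+\log y=\tau$. Then
\begin{equation}\label{glue}
Y^+=Y^-D(e^{\alpha\tau/2}).
\end{equation}

Now let $T(x,y,s)$ be the expression of a projective connection in the coordinate $\log x$. Assume it is holomorphic and $T(0)=-\alpha_0^2/2$. The lemma applies to the companion matrix $\left(\begin{smallmatrix}0&1\\-T/2&0\end{smallmatrix}\right)$ of (\ref{hill}). The entries $P_{11}$ and $P_{12}$ do not vanish at $0$, because the columns of $P(0)$ are eigenvectors of that matrix. We obtain two developing maps
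\begin{equation}\label{gluew}
w^+=\frac{P_{12}}{P_{11}}\,x^{-\alpha},\qquad
w^-=\frac{P_{11}}{P_{12}}\,y^{-\alpha},\qquad
w^+w^-=e^{-\alpha\tau}.
\end{equation}

\section{Flat bundles on degenerating curves}

\subsection{Pants decompositions}\label{pants}

We recall some classical facts (see \cite{goldman}). Let $M_1,M_2,M_3\in SL(2,\bC)$ have product $I$ and traces $x_1,x_2,x_3$, and set
$$\Delta=x_1^2+x_2^2+x_3^2-x_1x_2x_3-4 .$$
The triple is irreducible if and only if $\Delta\neq0$. In that case the traces determine it up to conjugation, and the conjugating matrix is unique up to sign. If $x_i\in(-2,2)$ and $\Delta<0$, the triple is conjugate into $SU(2)$. A triple with product $-I$ is reduced to this case by changing the three signs.

\begin{definition}
A pants decomposition of $\Sigma$ is adapted to $\rho$ if the image of each of its curves is loxodromic, that is, has trace outside $[-2,2]$, and the restriction of $\rho$ to each pair of pants is irreducible.
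\end{definition}

Gallo, Kapovich and Marden \cite[Part A]{gkm} proved that for every non-elementary $\rho:\Pi\to PSL(2,\bC)$ there is a pants decomposition such that $\rho$ maps the group of each pair of pants isomorphically onto a Schottky group. This decomposition is adapted. We need to choose the dual graph as well (compare \cite{dls}).

\begin{lemma}\label{adapted}
Let $\rho$ be non-elementary and let $\Gamma$ be a connected trivalent graph with $2g-2$ vertices. There is a pants decomposition adapted to $\rho$ with dual graph $\Gamma$.
\end{lemma}
\begin{proof}
Any two such graphs are joined by a sequence of moves, each of which changes the pairing of the boundary curves of a four-holed sphere \cite{ht}. It is enough to perform one move while keeping the decomposition adapted.

Lift $\rho$ on the four-holed sphere. Choose boundary loops with $a_1a_2a_3a_4=1$, such that the old curve is $c=a_1a_2$ and the new pairing joins $a_2$ to $a_3$. The Dehn twists $c_n=a_2c^na_3c^{-n}$ all give the new pairing. Let $\rho(c)=D(\lambda)$ with $|\lambda|>1$, and let $A=\rho(a_2)$, $B=\rho(a_3)$. The off-diagonal entries of $A$ and $B$ are not zero, by irreducibility. Hence
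$$\tr\rho(c_n)=A_{11}B_{11}+A_{22}B_{22}+A_{21}B_{12}\lambda^{2n}+A_{12}B_{21}\lambda^{-2n}$$
tends to infinity. For large $n$ the element $\rho(c_n)$ is loxodromic. Moreover $\Delta\neq0$ on both new pairs of pants, since their other traces do not depend on $n$.
\end{proof}

Let $\Gamma_2$ be the graph with two vertices joined by three edges. Obtain $\Gamma_{g+1}$ from $\Gamma_g$ by replacing a vertex with a triangle. These graphs have no loops. In each genus there is also a graph with a loop. For $g=2$ take two loops joined by an edge; for $g>2$ join a loop to the midpoint of an edge of $\Gamma_{g-1}$.

\subsection{Opening the nodes}

Let $\Gamma$ have vertex set $\mathsf V$ and edge set $\mathsf E$, so that $|\mathsf E|=3g-3$. We write each edge as an ordered pair $e=(h,\bar h)$ of half-edges. A number indexed by $e$ will also be indexed by $h$ and $\bar h$.

For each vertex $v$ take a sphere with coordinate $z$. Assign to the three half-edges $h$ at $v$ the three cube roots of unity $p_h$, and set $x_h=2(z-p_h)$. For small $t\in\bC^{\mathsf E}$, remove the disks $|x_h|\leq|t_e|$ and identify the annuli $|t_e|<|x_h|<1$ in pairs by
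$$x_hx_{\bar h}=t_e .$$
For $t_e=0$ we keep a node instead. This gives a proper flat family of stable curves $X_t$ of genus $g$. Its relative dualizing sheaf $\omega$ is generated near a node by $dx_h/x_h=-dx_{\bar h}/x_{\bar h}$. By Grauert's theorem, the spaces $H^0(X_t,\omega)$ and $H^0(X_t,\omega^2)$ form holomorphic vector bundles of ranks $g$ and $3g-3$.

Let $\Sigma_v$ be the sphere of $v$ minus the three disks $|x_h|<r$. Here $r$ is small, and we always take $|t_e|<r^2$. Given a pants decomposition of $\Sigma$ with graph $\Gamma$, we identify the oriented surface $\Sigma$ with the union of the $\Sigma_v$ and of one cylinder $[0,1]\times\bR/2\pi\bZ$ for each edge. A choice of logarithms $\tau_e$ of the $t_e\neq0$ determines a marking $\Sigma\to X_t$. It is the identity on each $\Sigma_v$, and it sends the point $(\lambda,\vartheta)$ of a cylinder to
$$\log x_h=(1-\lambda)\log r+\lambda(\tau_e-\log r)+i\vartheta .$$
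The {\em seam} $\vartheta=0$ joins $x_h=r$ to $x_{\bar h}=r$. Formulas (\ref{glue}) and (\ref{gluew}) hold along it.

\subsection{Prescribing the monodromy}

Let $(S,s_0)$ be a germ of complex manifold, with a holomorphic map $t:S\to\bC^{\mathsf E}$ such that $t(s_0)=0$. On the curves $X_{t(s)}$ we consider a holomorphic family of equations of one of two kinds.
\begin{enumerate}
\item[(I)] Systems $dY=\Theta Y$, where $\Theta$ is a section of $sl(2,\bC)\otimes\omega$. The structure group is $SL(2,\bC)$.
\item[(II)] Projective connections that are holomorphic near the nodes in the coordinates $\log x_h$. Their only poles are ramification points, and $k_v$ of these lie in the interior of $\Sigma_v$. The structure group is $PSL(2,\bC)$.
\end{enumerate}
We assume that the exponents at $s_0$ are not integers. Section 2 gives holomorphic exponents $\alpha_e(s)$ and frames $Y_h=Y^+$, $Y_{\bar h}=Y^-$.

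For every $s$, even if some $t_e$ vanish, we get a flat bundle on each $\Sigma_v$. Choose boundary loops of $\Sigma_v$ with product $1$. Their monodromy matrices $M_h(s)$ are holomorphic in $s$, and
\begin{equation}\label{traces}
\begin{array}{lll}
{\rm (I)}&\tr M_h=2\cos\pi\alpha_h,&\prod M_h=I,\\[1mm]
{\rm (II)}&\tr M_h=-2\cos\pi\alpha_h,&\prod M_h=(-I)^{k_v}.
\end{array}
\end{equation}
In case (II) we have used (\ref{hill}) in the coordinate $z$. Its solutions differ from those in the coordinate $\log x_h$ by a factor $x_h^{1/2}$, and they are single-valued near $z=\infty$.

\begin{lemma}\label{match}
Let $\rho$ be a representation in the structure group, and let the decomposition be adapted to $\rho$. Assume that the $\alpha_e$ are constant on $S$. Assume also that for each $v$ the images under $\rho$ of the three boundary loops, suitably lifted in case {\rm (II)}, have the traces and the product in (\ref{traces}). Then there are nowhere vanishing holomorphic functions $\mu_e$ on $S$ with the following property. If
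\begin{equation}\label{first}
t_e(s)=e^{\tau_e}\quad\text{and}\quad e^{\alpha_e\tau_e/2}=\mu_e(s)\qquad\text{for all }e,
\end{equation}
then the equation on $X_{t(s)}$, marked by $\tau$, has monodromy $\rho$.
\end{lemma}
\begin{proof}
By the facts recalled in \ref{pants}, the flat bundle on $\Sigma_v$ is isomorphic to the restriction of the flat bundle of $\rho$. The isomorphism can be chosen holomorphic in $s$: it spans the kernel of a linear system of constant rank, and we normalize its determinant.

Through these isomorphisms, regard $Y_h$ and $Y_{\bar h}$ as frames of the bundle of $\rho$, and compare them by parallel transport along the seam. In both frames the holonomy around the cylinder is $D(e^{\pi i\alpha_e})$. This element is loxodromic, so its centralizer is the diagonal subgroup. Hence
$$Y_h=Y_{\bar h}D(\mu_e(s))$$
with $\mu_e$ holomorphic and nowhere zero. In other words, the bundle of $\rho$ is obtained from the bundles on the $\Sigma_v$ by the gluing matrices $D(\mu_e(s))$. By (\ref{glue}), the bundle of the equation is obtained by the matrices $D(e^{\alpha_e\tau_e/2})$.
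\end{proof}

\section{Existence results}

We fix a non-elementary $\rho:\Pi\to PSL(2,\bC)$ and treat a) and b) together.

If $\rho$ lifts, we fix a lift $\tilde\rho$ and a graph $\Gamma$ with a loop. All its vertices will be called {\em ordinary}.

If $\rho$ does not lift, we take $\Gamma=\Gamma_g$. One vertex $v_0$ will be called {\em exceptional} and the others ordinary. Now $\tilde\rho$ denotes a lift of $\rho$ on the complement of a point of $\Sigma_{v_0}$. Its monodromy around that point is $-I$.

In both cases we use an adapted decomposition with graph $\Gamma$ (lemma \ref{adapted}). For its curves $c_e$ we choose $\sigma_e\in\bC$ with
\begin{equation}\label{sigma}
\tr\tilde\rho(c_e)=-2\cos\pi\sigma_e .
\end{equation}
The $\sigma_e$ are not real, and we are free to add even integers to them.

\subsection{A Bryant pair on the nodal curve}

A section $Q$ of $\omega^2$ on $X_0$ is determined by its coefficients $\kappa_e$ of $(dx_h/x_h)^2$ at the nodes, and these are arbitrary. On the sphere of $v$ it is
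$$Q=\frac{N(z)\,dz^2}{(z^3-1)^2},\qquad N=N_0+N_1z+N_2z^2,\qquad N_k=3\sum_{h\ {\rm at}\ v}\kappa_hp_h^{1-k}.$$
We let $Q^0$ be the section with
$$\kappa_e=\kappa^0_e:=\tfrac14\big(\sigma_e^2-\tfrac19\big)\neq0 .$$
We may assume that at every vertex
\begin{equation}\label{generic}
N_0N_1N_2\,(N_1^2-4N_0N_2)\neq0 .
\end{equation}
Indeed the left side is a non-zero polynomial in $\kappa$. To see this, put $\kappa_e=1$ on one edge at $v$ that is not a loop, and $\kappa_e=0$ on the others. So it is a non-zero polynomial in $\sigma$, and $\sigma+(2\bZ)^{\mathsf E}$ is Zariski dense. By (\ref{generic}) the polynomial $N$ has two distinct non-zero roots $a,b$, and $a+b\neq0$. They are not cube roots of unity, since $N(p_h)=9p_h\kappa_h$.

On an ordinary sphere we define
\begin{equation}\label{flat}
T^0={\bf S}(w^0),\qquad dw^0=N(z)\,(z^3-1)^{-4/3}\,dz .
\end{equation}
This connection is regular at infinity and has the ramification points $a$ and $b$.

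On the exceptional sphere we want the single ramification point $a$. Consider
\begin{equation}\label{exc}
\frac{4z}{(z^3-1)^2}+\frac{-\frac32(a^3-1)+q\,(z-a)}{(z-a)^2(z^3-1)},\qquad q\in\bC .
\end{equation}
These are all the connections that have exponent $1/3$ at the $p_h$, have the form (\ref{pole}) at $a$, and are regular elsewhere. Expanding at $a$ we find
\begin{equation}\label{excbeta}
\beta=\frac{(q+\frac32a^2)^2-a}{(a^3-1)^2}.
\end{equation}
We define $T^0$ by one of the two roots $q$. They are simple because $a\neq0$.

On every sphere, the expression of $T^0$ in the coordinate $\log x_h$ is holomorphic at $x_h=0$ with value $-1/18$. So the pieces agree at the nodes. The exponents of $T^0$ are $1/3$, and those of $T^0-2Q^0$ are the $\sigma_e$.

\subsection{The variety of Bryant pairs}

\begin{proposition}\label{variety}
There is a holomorphic family $(Q,T)$ on the curves $X_t$, parametrized by $s=(t,\theta)\in\bC^{\mathsf E}\times\bC^{\mathsf E}$ near $s_0=(0,\frac13,\ldots,\frac13)$, such that:
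\begin{enumerate}
\item[i)] at $s_0$ it equals $(Q^0,T^0)$;
\item[ii)] $T$ and $T-2Q$ are families of kind {\rm (II)}, with $k_v=2$ for ordinary $v$ and $k_{v_0}=1$;
\item[iii)] the exponents of $T$ are the $\theta_e$, and those of $T-2Q$ are the constants $\sigma_e$;
\item[iv)] if $X_t$ is smooth, $(Q,T)$ is a Bryant pair. It has no branch point if $\rho$ lifts, and one otherwise.
\end{enumerate}
\end{proposition}
\begin{proof}
Trivializing the bundle of the $H^0(X_t,\omega^2)$, we get a family $Q(t,\kappa)$ over a small polydisk $B$ centered at $(0,\kappa^0)$, which for $t=0$ is the one above. Let $\cX\to B$ be the family of curves. As $Q^0$ does not vanish at the nodes, the zeros of $Q$ are simple and form $4g-4$ sections of $\cX\to B$. Let $Z$ be their union, from which we omit the zero $b$ of the exceptional sphere if there is one. Let $k$ be the number of sections in $Z$.

Consider the relative projective connections that have the form (\ref{pole}) along $Z$, are holomorphic near the nodes in the coordinates $\log x_h$, and are regular elsewhere. They exist locally on $\cX$ and form a torsor under $\omega^2(Z)$. On each fibre $H^1(\omega^2(Z))=0$, by duality. Since $B$ is Stein, $H^1(\cX,\omega^2(Z))=0$, and the torsor has a global section. Moreover the direct image of $\omega^2(Z)$ is locally free of rank $3g-3+k$ and commutes with base change. So the triples $(t,Q,T)$, with $T$ a connection of this form on $X_t$, are the points of a manifold $\cT$ of dimension $9g-9+k$.

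Apply lemma \ref{neck} to $T$ and to $T-2Q$ near $(0,Q^0,T^0)$. It gives holomorphic exponents $\theta_e$ and $\hat\sigma_e$ on $\cT$. Together with the $k$ functions $\beta$ of (\ref{nolog}) they define
$$\Phi=(t,\theta,\hat\sigma,\beta):\cT\to\bC^{9g-9+k}.$$
We show that $d\Phi$ is injective at $(0,Q^0,T^0)$.

A vector in the kernel is tangent to $t=0$. There $\hat\sigma_e^2-\theta_e^2=4\kappa_e$, so the variation of $Q$ is zero. The variation $\dot T$ of $T$ is then a section of $\omega^2(Z)$ on $X_0$. As $\dot\theta=0$, it has at most simple poles at the $p_h$. On the exceptional sphere it is a variation of $q$ in (\ref{exc}), and it vanishes because $q$ is a simple root of (\ref{excbeta}). On an ordinary sphere
$$\dot T=\frac{l(z)\,dz^2}{(z-a)(z-b)(z^3-1)},\qquad \deg l\leq1 .$$
By (\ref{flat}), the coefficient $T_{-1}$ of $T^0$ at $a$ is $4a^2/(a^3-1)-1/(a-b)$. The linearization $T_{-1}\dot T_{-1}+\dot T_0=0$ of (\ref{nolog}) at $a$ becomes
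$$l'-\frac{2\,l(a)}{a-b}+\frac{a^2\,l(a)}{a^3-1}=0 .$$
Substitute $l'=(l(a)-l(b))/(a-b)$, and do the same at $b$. We get
$$(1-a^2b)\,l(a)+(1-a^3)\,l(b)=0,\qquad (1-b^3)\,l(a)+(1-ab^2)\,l(b)=0 .$$
The determinant is $(a+b)(a-b)^2\neq0$. Hence $l=0$.

So $\Phi$ is a local isomorphism. The required family is $\Phi^{-1}(t,\theta,\sigma,0)$.
\end{proof}

By (\ref{sigma}), lemma \ref{match} applies to $T-2Q$ with $\alpha_e=\sigma_e$. From now on $\mu_e(t,\theta)$ denotes the functions it provides.

\subsection{The unitary condition}

We now take $\theta$ {\em real} and study $T$. Let $w_h=w^+$ and $w_{\bar h}=w^-$ be its developing maps (\ref{gluew}). Continue the three maps $w_h$ of a vertex $v$ to a base point of $\Sigma_v$, along the arcs that define the boundary loops. They differ by M\"obius transformations that depend holomorphically on $s$. We regard them as three coordinates on one projective line. The monodromy $M_h$ multiplies $w_h$ by $e^{-2\pi i\theta_h}$. Hence a round metric invariant under the monodromy of $\Sigma_v$, if there is one, has the form
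\begin{equation}\label{round}
\frac{4C_h^2\,|dw_h|^2}{(1+C_h^2|w_h|^2)^2},\qquad C_h>0,
\end{equation}
in each of the three coordinates. For an ordinary vertex set
$$\varepsilon_v=\sum_{h\ {\rm at}\ v}\theta_h-1 .$$

\begin{lemma}\label{triangle}
There are continuous real functions $b_h(t,\theta)$, defined on a full neighborhood of $s_0$ in $\bC^{\mathsf E}\times\bR^{\mathsf E}$, with the following properties.
\begin{enumerate}
\item If $v$ is ordinary and $\varepsilon_v>0$, the monodromy of $T$ on $\Sigma_v$ preserves a round metric, and $\log C_h=\frac12\log\varepsilon_v+b_h$.
\item If $v$ is exceptional, it preserves a round metric, and $\log C_h=b_h$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v$ be ordinary and number its half-edges $1,2,3$. Let $\xi_i$ be the point of the projective line where $w_i=0$. We claim that $w_i(\xi_j)\neq0,\infty$ for $i\neq j$. It is enough to check this at $s_0$.

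At $s_0$ we use the coordinate $w^0$ of (\ref{flat}). Near $p_i$ it is a constant plus $x_i^{-1/3}$ times a unit. So that constant is $\xi_i$, and $w_i$ is a constant multiple of $w^0-\xi_i$. In particular $w_i(\xi_j)$ is finite. Suppose that two of the $\xi_i$ coincide. Two boundary loops generate the group, so all three $\xi_i$ equal one number $\xi$. Then $(w^0-\xi)(z^3-1)^{1/3}$ is an entire function of linear growth, say $q_0+q_1z$. Differentiating we get $N=-q_1-q_0z^2$. This contradicts $N_1\neq0$ and proves the claim.

If $\varepsilon_v>0$, there is a small spherical triangle with angles $\pi\theta_i$. The rotations by $2\pi\theta_i$ about its vertices, all in the same suitable sense, have product $1$. Lift them to $SU(2)$ with traces $-2\cos\pi\theta_i$. The product of the lifts is $+I$. Indeed, when the triangle shrinks to a point they tend to the matrices $-D(e^{\pi i\theta_i})$ with $\sum\theta_i=1$. This triple is irreducible, so by (\ref{traces}) it is conjugate to $(M_1,M_2,M_3)$. This gives the invariant metric.

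The multiplier of $M_i$ at $\xi_i$ is $e^{-2\pi i\theta_i}$ for each $i$, and it is not real. So the $\xi_i$ are the vertices of the triangle or of its antipodal image. Let $d$ be the distance from $\xi_1$ to $\xi_2$, and let $\eta=\pi(1+\varepsilon_v)/2$ be half the sum of the angles. By (\ref{round}) and the half-side formula of spherical trigonometry,
$$C_1^2\,|w_1(\xi_2)|^2=\tan^2\frac d2=
\frac{\sin(\pi\varepsilon_v/2)\,\cos(\eta-\pi\theta_3)}{\cos(\eta-\pi\theta_1)\cos(\eta-\pi\theta_2)} .$$
The angles $\eta-\pi\theta_i$ are close to $\pi/6$. By the claim, $C_1^2/\varepsilon_v$ extends to a positive continuous function near $s_0$. The same holds for $C_2$ and $C_3$, and the first statement follows.

At the exceptional vertex the matrices $-M_h$ have product $I$ and real traces close to $1$. So $\Delta$ is close to $-2$, and the triple is irreducible and conjugate into $SU(2)$. Its invariant hermitian form spans the kernel of a linear system of constant rank. Hence the round metric depends continuously on $s$.
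\end{proof}

By (\ref{gluew}), the round metrics on the two sides of the neck $e$ agree if
\begin{equation}\label{second}
\log C_h+\log C_{\bar h}=\theta_e\re\tau_e .
\end{equation}
In fact $(C_hw_h)(C_{\bar h}w_{\bar h})$ is then a constant of modulus one. If (\ref{second}) holds for all $e$, the flat $\bP^1$-bundle of $T$ has a parallel round metric on the whole of $X_t$. So the monodromy of $T$ is conjugate into $PSU(2)$.

\subsection{Solution of the period problem}

\begin{theorem}\label{existence}
There are points $(t,\theta)\in\bC^{\mathsf E}\times\bR^{\mathsf E}$ arbitrarily close to $s_0$, with all $t_e\neq0$, and markings of $X_t$, for which $T-2Q$ has monodromy $\rho$ and the monodromy of $T$ is conjugate into $PSU(2)$.
\end{theorem}
\begin{proof}
We must solve (\ref{first}) and (\ref{second}) with all $\varepsilon_v>0$.

Let $\mathsf V'$ be the set of ordinary vertices. Define $J:\bR^{\mathsf E}\to\bR^{\mathsf V'}$ by
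$$(J\varphi)_v=\sum_{h\ {\rm at}\ v}\varphi_h .$$
For an edge $e$ with ends $v,v'$ we have $({}^tJu)_e=u_v+u_{v'}$, where $u_{v_0}=0$. The map ${}^tJ$ is injective. Indeed an element of its kernel changes sign along every edge, and it vanishes at the vertex of a loop or at $v_0$. Put $\nu_e=\frac12$ if $e$ has an end at $v_0$, and $\nu_e=1$ otherwise. Then $2\nu_e$ is the number of ordinary ends of $e$. The linear map
$$\mathcal L(\varphi,u)=(\nu\varphi+{}^tJu,\ J\varphi)$$
of $\bR^{\mathsf E}\times\bR^{\mathsf V'}$ is invertible. For if $\mathcal L(\varphi,u)=0$, pairing the first component with $\varphi$ gives $\sum\nu_e\varphi_e^2=0$. So $\varphi=0$, and then $u=0$.

Fix a compact neighborhood $K=\{|t_e|\leq r_0,\ |\theta_e-\frac13|\leq r_0\}$ of $s_0$ on which the $b_h$ and branches of $\log\mu_e$ are defined. Let $R$ be a large real number. Since $\sigma_e$ is not real, $\re(4\pi i/\sigma_e)\neq0$. We can therefore choose integers $n_e$ such that $\re(4\pi i\,n_e/\sigma_e)+\nu_eR$ is bounded independently of $R$. Define on $K$
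$$\tau_e=\frac{2}{\sigma_e}\big(\log\mu_e(t,\theta)+2\pi i\,n_e\big),\qquad
\re\tau_e=-\nu_eR+\lambda_e(t,\theta).$$
The functions $\lambda_e$ are continuous and bounded independently of $R$. The second equation in (\ref{first}) holds by definition.

We look for a solution of the form
$$\theta_e=\frac13+\frac{\varphi_e}{R},\qquad \varepsilon_v=\exp\Big(2u_v-\frac R3\Big).$$
These two formulas are compatible when $(J\varphi)_v=R\,e^{-R/3}e^{2u_v}$. By lemma \ref{triangle}, equation (\ref{second}) reads
$$({}^tJu)_e-\frac{\nu_eR}3+b_h+b_{\bar h}=-\frac{\nu_eR}{3}-\nu_e\varphi_e+\theta_e\lambda_e .$$
The terms in $R$ cancel. So the whole problem is the system
\begin{equation}\label{system}
t_e=e^{\tau_e},\qquad
\mathcal L(\varphi,u)=\Big((\theta_e\lambda_e-b_h-b_{\bar h})_e,\ \big(R\,e^{-R/3}e^{2u_v}\big)_v\Big).
\end{equation}

The norm of $(\theta_e\lambda_e-b_h-b_{\bar h})_e$ is bounded on $K$ by a constant $c_1$ independent of $R$. Put $c=\|\mathcal L^{-1}\|(c_1+1)$ and consider the compact convex set
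$$\{(t,\varphi,u):\ |t_e|\leq r_0,\ \|(\varphi,u)\|\leq c\}.$$
If $R$ is large, then on this set $(t,\theta)\in K$, $|e^{\tau_e}|\leq r_0$, and the last component in (\ref{system}) has norm at most $1$. After applying $\mathcal L^{-1}$, the system (\ref{system}) is thus the fixed point equation of a continuous map of this set to itself. Brouwer's theorem gives a solution.

For this solution $t_e\neq0$ and $\varepsilon_v>0$, so lemmas \ref{match} and \ref{triangle} do apply. Finally $(t,\theta)\to s_0$ as $R\to\infty$.
\end{proof}

\noindent{\em Proof of the Existence Theorem.} The conditions in a) are necessary by proposition \ref{necessary}. For non-elementary $\rho$, apply proposition \ref{pair} to the Bryant pairs of theorem \ref{existence}. By proposition \ref{variety} iv), we get an immersion if $\rho$ lifts, and a map with one branch point of order one otherwise. As $t\to0$, the curves $X_t$ tend to the nodal curve $X_0$. \qed
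\medskip

\noindent{\em Proof of the Corollary.} An oriented $3$-manifold has $w_2=0$, so the holonomy of $M$ lifts to $SL(2,\bC)$. Let $\rho$ be the representation induced by the given map. An immersion with monodromy $\rho$ descends to $\Sigma\to M$. It is homotopic to the given map because $M$ is aspherical. The first two assertions now follow from the Existence Theorem.

If $M$ is closed, $\pi_1(M)$ contains a Schottky group of rank two, and $\Pi$ maps onto it for every $g\geq2$. By Kahn and Markovi\'c \cite{km}, $\pi_1(M)$ also contains the group of a closed surface of genus at least two. \qed

\section{Higgs fields with prescribed holonomy}

In this section we drop the condition $\det\Theta=0$ and consider the systems $dF=\Theta F$, with $\Theta\in sl(2,\bC)\otimes H^0(X,\omega_X)$. Such a system has monodromy $\rho$ if it has a solution $F:\widetilde X\to SL(2,\bC)$ with $F\circ\gamma=F\rho(\gamma)^{-1}$.

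\subsection{Higgs fields on the nodal curve}

Take $\Gamma=\Gamma_g$. By means of residues, $sl(2,\bC)\otimes H^0(X_0,\omega)$ is identified with
$$\cA_g=\Big\{(A_h):\ A_h\in sl(2,\bC),\ \ A_{\bar h}=-A_h,\ \ \sum_{h\ {\rm at}\ v}A_h=0\Big\}.$$
The squares of the exponents at the nodes are the components of
$$\Psi:\cA_g\to\bC^{\mathsf E},\qquad \Psi_e=-4\det A_h .$$

\begin{lemma}\label{dominant}
There is a non-empty Zariski open set of $\bC^{\mathsf E}$ each point of which has a preimage where $d\Psi$ is surjective.
\end{lemma}
\begin{proof}
The image of the locus where $d\Psi$ is surjective is constructible, and open in the usual topology. So it suffices to show that this locus is not empty. By induction on $g$, we find a point of it where the three residues at each vertex span a plane. Recall that $\det$ is a non-degenerate quadratic form on $sl(2,\bC)$.

For $g=2$ the residues are $A_1$, $A_2$ and $-A_1-A_2$. Up to a linear isomorphism, $\Psi$ is the Gram matrix of $A_1,A_2$. It is a submersion where they are independent.

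Now replace a vertex with residues $A_1,A_2,A_3$ by a triangle. Then $\cA_{g+1}=\cA_g\times sl(2,\bC)$, and up to sign the new edges carry $B$, $B+A_1$ and $B+A_1+A_2$. Choose $B$ outside the plane of $A_1,A_2$. These three matrices form a basis, so the derivative of their determinants with respect to $B$ is invertible. The other components of $\Psi$ do not depend on $B$. Hence $d\Psi$ is surjective. Each new vertex carries two elements of that basis, so its residues span a plane.
\end{proof}

\subsection{The Riemann--Hilbert problem}

\noindent{\em Proof of the Holonomy Theorem.} Suppose first that an irreducible elementary $\rho$ is the monodromy of a system. If $\rho$ is unitary, $\tr FF^\ast$ is a subharmonic function on $X$. Then $F$ is constant and $\rho$ is trivial, which is absurd. Otherwise $\rho$ preserves a pair of lines $\bC e_1,\bC e_2$, and some $\gamma$ exchanges them. On a double covering of $X$, the two entries of $Fe_i$ are holomorphic sections of one line bundle of degree zero. So they are proportional, and $[Fe_i]\in\bP^1$ is constant. Applying $\gamma$ we get $[Fe_1]=[Fe_2]$, against $\det F=1$.

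Now let $\rho$ be non-elementary. Take an adapted decomposition with graph $\Gamma_g$ and curves $c_e$. Choose $\alpha_e$ with $2\cos\pi\alpha_e=\tr\rho(c_e)$. These numbers are not real. Adding even integers, we may assume that $(\alpha_e^2)$ lies in the open set of lemma \ref{dominant}. We get a Higgs field $\Theta^0$ on $X_0$ with exponents $\alpha_e$, at which $d\Psi$ is surjective.

By lemma \ref{neck}, the exponents are holomorphic functions near $\Theta^0$ on the total space of the bundle of the $sl(2,\bC)\otimes H^0(X_t,\omega)$. Their restriction to the fibre $t=0$ is a submersion. The implicit function theorem gives a holomorphic section $\Theta(t)$ with constant exponents $\alpha_e$. This is a family of kind (I), and lemma \ref{match} provides functions $\mu_e(t)$. For integers $n_e$ put
$$\tau_e(t)=\frac2{\alpha_e}\big(\log\mu_e(t)+2\pi i\,n_e\big).$$
Choose the $n_e$ so that all the numbers $\re(4\pi i\,n_e/\alpha_e)$ are large and negative. Then $t\mapsto(e^{\tau_e(t)})$ maps a small closed polydisk to itself, and it has a fixed point. There (\ref{first}) holds, so $X_t$ is smooth and $\Theta(t)$ has monodromy $\rho$. These fixed points tend to $0$ as the $|n_e|$ grow, which gives infinitely many non-isomorphic curves. \qed

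\begin{corollary}
Let $\Lambda\subset SL(2,\bC)$ be a discrete subgroup. Every non-elementary homomorphism $\Pi\to\Lambda$ is induced by a holomorphic map $X\to\Lambda\backslash SL(2,\bC)$, for infinitely many non-isomorphic complex structures $X$ on $\Sigma$.
\end{corollary}
\begin{proof}
The map $F^{-1}$ satisfies $F^{-1}\circ\gamma=\rho(\gamma)F^{-1}$, so it descends to $X$.
\end{proof}

\end{document}
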